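\documentclass[a4paper,11pt]{article}
\usepackage[plainpages=false]{hyperref}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{clm}[thm]{Claim}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\cD{\mathcal D}
\DeclareMathOperator{\tr}{tr}

\title{On the sharp Sobolev exponent for the interior regularity of Hessian equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that an admissible weak solution of the $k$-Hessian equation, with positive $C^{\alpha}$ right hand side, is $C^{2,\alpha}$ as soon as its Laplacian is locally in $L^{k(k-1)/2}$. For the complex $k$-Hessian equation the exponent is $k(k-1)$. These exponents do not depend on the dimension. They are sharp for $k\geq 3$ in the real case and for $k\geq 2$ in the complex case. This closes the gap between the examples of Pogorelov and B{\l}ocki and the regularity theorems of Urbas and Dinew-Ko{\l}odziej. As an application, we obtain a Liouville theorem under an integral bound on the Laplacian. The key step is a maximum principle which shows that the largest values of an averaged Laplacian cannot be confined to a set of real (respectively complex) codimension greater than $k-1$.
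\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Omega$ be a domain in $\R^n$ or $\C^n$, let $2\leq k\leq n$, and let $\sigma_k$ denote the $k$-th elementary symmetric function of the eigenvalues of a matrix. Consider the real and complex Hessian equations
\begin{align}
\sigma_k(D^2u)&=f \quad\textrm{in}\ \Omega\subset\R^n,\label{real}\\
\sigma_k(u_{i\bar j})&=f \quad\textrm{in}\ \Omega\subset\C^n,\label{complex}
\end{align}
with $f>0$. A solution always means a continuous admissible viscosity solution (Definition \ref{def solution}). Such a solution is subharmonic, but it can be singular even when $f$ is analytic. For (\ref{real}) with $k\geq 3$ this is shown by Pogorelov's example \cite{Po}, see Urbas \cite{U90}. For (\ref{complex}) it is shown by B{\l}ocki's example \cite{Bl}. These examples lie in $W^{2,p}$ exactly when $p<p_k$, where
\begin{equation}\label{pk}
p_k=\frac{k(k-1)}{2}\ \ \textrm{for (\ref{real})},\qquad p_k=k(k-1)\ \ \textrm{for (\ref{complex})}.
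\end{equation}

A basic question is for which $p$ the solutions in $W^{2,p}$ are classical. For the Monge-Amp\`ere equations ($k=n$) and regular $f$, the condition $p>p_n$ suffices by the work of Urbas \cite{U88} and B{\l}ocki-Dinew \cite{BD}. Collins-Mooney \cite{CM} reached $p=p_n$ in the real case. For $k<n$, Urbas proved regularity for (\ref{real}) when $p>kn/2$ in \cite{U00}, and when $p>k(n-1)/2$ in \cite{U01}. Dinew-Ko{\l}odziej \cite{DK} treated (\ref{complex}) when $p>n(k-1)$. These thresholds grow with the dimension, while (\ref{pk}) does not. To our knowledge, the range in between has remained open since these works. We show that the examples give the true threshold.

\begin{thm}\label{main}
Suppose $2\leq k\leq n$, $0<\alpha<1$, and $f\in C^{\alpha}_{loc}(\Omega)$ is positive. Let $u$ be a solution of (\ref{real}) or (\ref{complex}).
\begin{itemize}
\item If $\Delta u\in L^{p_k}_{loc}(\Omega)$, then $u\in C^{2,\alpha}_{loc}(\Omega)$.
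\item If $p>p_k$ and $\Omega'\Subset\Omega''\Subset\Omega$, then $\|u\|_{C^{2,\alpha}(\Omega')}$ is bounded in terms of $n,k,p,\alpha,\Omega',\Omega''$, $\inf_{\Omega''}f$, $\|f\|_{C^\alpha(\Omega'')}$, $\|u\|_{L^\infty(\Omega'')}$ and $\|\Delta u\|_{L^p(\Omega'')}$.
\end{itemize}
\end{thm}

\begin{rmk}
The exponent cannot be lowered for (\ref{real}) with $k\geq3$, or for (\ref{complex}) with $k\geq 2$; see Appendix A. The exponent is new for $k<n$. For instance, for the real $\sigma_3$ equation the condition $p>3(n-1)/2$ becomes $p\geq 3$. For the complex $\sigma_2$ equation the condition $p>n$ becomes $p\geq2$. Moreover, the results for $k<n$ quoted above differentiate $f$ twice, whereas we need only H\"older continuity.
\end{rmk}

\begin{rmk}
The real case $k=2$ is special, because Pogorelov's construction does not apply. Interior estimates with no integrability hypothesis are known there, see for example Warren-Yuan \cite{WY} and Shankar-Yuan \cite{SY}. Our proof covers this case, but we claim neither sharpness nor novelty for it.
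\end{rmk}

\begin{rmk}
We assume no convexity beyond admissibility. For convex solutions of (\ref{real}), singularities can be studied through contact sets of supporting planes and the estimate of Chou-Wang \cite{ChW}, as in the work of Mooney \cite{Mo} and Hu \cite{Hu}. General admissible solutions need not have supporting planes.
\end{rmk}

The estimate in Theorem \ref{main} has the following application.

\begin{thm}\label{Liouville}(Liouville Theorem)
Suppose $u$ solves (\ref{real}) on $\R^n$, or (\ref{complex}) on $\C^n$, with $f\equiv1$. Suppose that for some $p>p_k$ we have $\Delta u\in L^p_{loc}$ and
\[
\liminf_{R\to\infty}\frac{1}{|B_R|}\int_{B_R}(\Delta u)^p<\infty .
\]
Then $D^2u$, respectively $(u_{i\bar j})$, is constant.
\end{thm}

We return to Theorem \ref{main}. After rescaling a small ball, we may assume that
\begin{equation}\label{standing}
u\ \textrm{is a solution in}\ B_3,\qquad \Lambda^{-1}\leq f\leq\Lambda,\qquad [f]_{C^\alpha(B_3)}\leq\Lambda .
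\end{equation}
What we actually prove is the following estimate. Here $\Delta u$ is a priori a nonnegative measure, and $(\Delta u-t)_+$ is the positive part of the measure $\Delta u-t\,dx$.

\begin{thm}\label{Laplacian}
There are $\varepsilon_*>0$ and $C$, depending only on $n,k,\alpha,\Lambda$, with the following property. Suppose (\ref{standing}) holds and, for some $T\geq1$,
\begin{equation}\label{tail}
t^{p_k-1}\int_{B_3}(\Delta u-t)_+\leq\varepsilon_*\qquad\textrm{for all}\ t\geq T.
\end{equation}
Then $\Delta u\leq CT^2$ in $B_{1/2}$. Moreover, $\|u\|_{C^{2,\alpha}(B_{1/4})}$ is bounded in terms of $n,k,\alpha,\Lambda,T$ and $\|u\|_{L^\infty(B_{1/2})}$.
\end{thm}

\begin{rmk}
When $p_k>1$, condition (\ref{tail}) holds for large $T$ if $\Delta u\in L^1(B_3)$ and $t^{p_k}|\{\Delta u>t\}|\to0$. In the examples of Appendix A, $t^{p_k}|\{\Delta u>t\}|$ stays bounded. So the smallness of $\varepsilon_*$ cannot be dropped.
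\end{rmk}

Let $U(\cdot,r)$ be the mollification of $u$ at scale $r$ (see (\ref{def U})), and set
\[
h(x,r)=U(x,r)-u(x),\qquad \gamma=2-\frac2k .
\]
Then $h/r^2$ is an average of $\Delta u$ near $x$. On the singular set of the examples, $h$ is comparable to $r^\gamma$. The first half of the proof shows that every singular solution must reach this size.

\begin{prop}\label{eps regularity}
There are $\varepsilon_0,r_1\in(0,\frac12]$, depending only on $n,k,\alpha,\Lambda$, with the following property. Suppose (\ref{standing}) holds, $0<r_0\leq r_1$, and $h\leq\varepsilon_0r^\gamma$ on $\overline B_{3/2}\times(0,r_0]$. Then
\[
h(x,r)\leq 2\varepsilon_0\,r_0^{-2/k}\,r^2\qquad\textrm{on}\ B_{1/2}\times(0,r_0].
\]
\end{prop}

This is a borderline form of the $C^{1,\beta}$ criterion, $\beta>1-2/k$, which Urbas \cite{U00} proved for (\ref{real}) with regular $f$. For the complex Monge-Amp\`ere equation with H\"older $f$, that criterion was recently obtained by Deng-Hu-Huang-Liu-Sheng-Zhang \cite{DHHLSZ}. The second half of the proof is the main point of this paper.

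\begin{prop}\label{thin}
For every $\varepsilon>0$ there are $\varepsilon_*\in(0,1]$ and $C_\varepsilon\geq2$, depending only on $n,k,\alpha,\Lambda,\varepsilon$, such that (\ref{standing}) and (\ref{tail}) imply
\[
h(x,r)\leq\varepsilon r^\gamma\qquad\textrm{for}\ x\in\overline B_{3/2},\quad 0<r\leq(C_\varepsilon T)^{-k}.
\]
\end{prop}

The argument has parallels in the work of Chen and Wang \cite{CW} on the conical K\"ahler-Ricci flow. They prove a $C^{2,\alpha}$ estimate by passing to the worst point and the worst scale, where a Liouville theorem gives a contradiction. That theorem rests on two facts about the trace of the metric. First, the trace is subharmonic, and it is rigid at a maximum. Second, the divisor is too thin to hide the maximum, since a small perturbation moves the maximum point off it. The second fact is a device of Jeffres \cite{Jef}, which they extend to bounded functions.

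In our problem the trace is unbounded and the singular set is not given in advance, so the lemmas of \cite{CW} do not apply directly. We work with $h$ in place of the trace. We maximize a weighted form of $h$ over points and scales. A quantitative rigidity lemma shows that, at the maximum, the mollification is a strict subsolution. We then perturb the weight by every linear function of slope less than one. The equation forces the maximum points to sweep out a set of real (respectively complex) codimension at most $k-1$. Condition (\ref{tail}) does not allow $h$ to be large on so big a set. This is why $k-1$ takes the place of the dimension in the exponent.

Several tools are borrowed from other sources. The quantity $h/r^2$ was used by Bedford-Taylor \cite{BT}, and for the present problem in \cite{BD,DK}. Maximizing over a length scale against a concave modulus is in the spirit of Ishii-Lions \cite{IL}. The maximum principle for the difference of a subsolution and a solution is an instance of the duality of Harvey-Lawson \cite{HL}. Measuring a set of contact points by the area formula is the Aleksandrov-Bakelman-Pucci method, in the sliding form used by Savin \cite{Sa}. The saddle matrices in Lemma \ref{algebra} are those of the barriers in \cite{Mo,Hu}.

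Organization of this article: Section \ref{sec notation} fixes the notation and collects elementary facts. In Section \ref{sec main} we deduce Theorems \ref{Laplacian} and \ref{main} from the two propositions. Section \ref{sec rigidity} contains the rigidity lemma. Propositions \ref{eps regularity} and \ref{thin} are proved in Sections \ref{sec eps} and \ref{sec thin}, and Theorem \ref{Liouville} in Section \ref{sec Liouville}. Appendix A recalls the singular examples.

\section{Convention of notations, admissible matrices, and mollification.}\label{sec notation}

\begin{Def}\label{def constants}
The letters $c$ and $C$ denote positive constants which depend only on $n,k,\alpha,\Lambda$, unless we say otherwise. They may change from line to line.
\end{Def}

We treat the two equations together, as equations on $\R^N$. Set
\[
N=n,\quad d=k-1\quad\textrm{for (\ref{real})};\qquad N=2n,\quad d=2(k-1)\quad\textrm{for (\ref{complex})}.
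\]
In both cases
\begin{equation}\label{exponents}
p_k=\frac{dk}{2}\geq1,\qquad 1\leq\gamma<2,\qquad \gamma+(k-1)(\gamma-2)=0 .
\end{equation}
For a real symmetric $N\times N$ matrix $A$, let $\widehat A=A$ in the real case. In the complex case, let $A\mapsto\widehat A$ be the linear map which takes $D^2u$ to $(u_{i\bar j})$. It preserves nonnegativity, and $\tr\widehat A=\frac14\tr A$. Let $\Gamma_k$ be the cone of symmetric (or Hermitian) matrices with $\sigma_1,\dots,\sigma_k>0$, and put
\[
\Gamma=\{A:\widehat A\in\Gamma_k\},\qquad S(A)=\sigma_k(\widehat A).
\]

We use the following classical facts (see \cite{CNS} and \cite[Chapter XV]{Lie}). The set $\Gamma$ is an open convex cone, it is stable under adding nonnegative matrices, and $S=0$ on $\partial\Gamma$. The functions
\begin{equation}\label{concave}
S^{1/k}\qquad\textrm{and}\qquad (S/\tr)^{1/(k-1)}
\end{equation}
are concave on $\Gamma$. In particular $S(A+B)\geq S(A)$ for $A\in\Gamma$ and $B\in\overline\Gamma$. The derivative of $\sigma_k$ is positive definite on $\Gamma_k$. Finally, Maclaurin's inequality gives $0<\sigma_{k-1}\leq C\sigma_1^{k-1}$ on $\Gamma_k$.

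\begin{Def}\label{def solution}
A function $u\in C^0(\Omega)$ is a solution if, for every $x\in\Omega$ and every $\phi$ of class $C^2$ near $x$, the following hold.
\begin{enumerate}
\item If $\phi$ touches $u$ from above at $x$, then $D^2\phi(x)\in\Gamma$ and $S(D^2\phi(x))\geq f(x)$.
\item If $\phi$ touches $u$ from below at $x$ and $D^2\phi(x)\in\Gamma$, then $S(D^2\phi(x))\leq f(x)$.
\end{enumerate}
\end{Def}

\begin{lem}\label{algebra}
There are constants $C_0$ and $M$, depending only on $n$ and $k$, such that the following hold.
\begin{enumerate}
\item If $A\in\Gamma$, $t\geq0$ and $S(A)>C_0t(\tr A)^{k-1}$, then $A-tI\in\Gamma$ and
\[
S(A-tI)\geq S(A)-C_0t(\tr A)^{k-1}.
\]
\item If $\Pi$ is the orthogonal projection onto a subspace of $\R^N$ of dimension $d+1$, then $M\Pi-I\in\Gamma$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Lemma \ref{algebra}]
As long as $A-sI\in\Gamma$, the derivative $-\frac{d}{ds}S(A-sI)$ is a fixed multiple of $\sigma_{k-1}(\widehat{A-sI})$. It is therefore at most $C_0(\tr A)^{k-1}$. Hence $S(A-sI)$ cannot reach zero for $s\leq t$, and item 1 follows.

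For item 2, we claim that the nonnegative matrix $\widehat\Pi$ has rank at least $k$. This is clear in the real case. In the complex case, the kernel of $\widehat\Pi$ is a complex subspace contained in $\ker\Pi$. Since $\ker\Pi$ has real dimension $2(n-k)+1$, this subspace has complex dimension at most $n-k$. Thus $\Pi\in\Gamma$ in both cases. The projections of rank $d+1$ form a compact set and $\Gamma$ is open, so one large $M$ works for all of them.
\end{proof}

Fix a smooth radial function $\rho$ with $\int\rho=1$, which is nonincreasing in $|z|$, positive in $B_1$, and zero outside $B_1$. When $\overline B_r(x)\subset\Omega$, define
\begin{equation}\label{def U}
U(x,r)=\int u(x+rz)\rho(z)\,dz,\qquad h(x,r)=U(x,r)-u(x).
\end{equation}
The function $U$ is smooth in $(x,r)$ for $r>0$, and $h\to0$ locally uniformly as $r\to0$. The symbols $D$ and $\Delta$ refer to the variable $x$, and we write $\cD=r\partial_r$.

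\begin{lem}\label{mollification}
If $u$ is a solution, then $D^2U(x,r)\in\Gamma$ and $S(D^2U(x,r))\geq\min_{\overline B_r(x)}f$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{mollification}]
Take $0<b<\min_{\overline B_r(x)}f$. The set $K=\{A\in\Gamma:S(A)\geq b\}$ is closed, convex, and stable under adding nonnegative matrices. Let $u^\delta$ be the sup-convolution of $u$, taken over a slightly larger closed ball on which $f\geq b$. For small $\delta$, it is semiconvex, and $D^2u^\delta\in K$ almost everywhere near $\overline B_r(x)$; see \cite{CIL}. The singular part of its distributional Hessian is nonnegative. So the Hessian of its mollification at $(x,r)$ lies in $K$. Let $\delta\to0$, and then let $b$ increase to the minimum.
\end{proof}

In particular $\mu=\Delta u$ is a nonnegative measure, and $\Delta U>0$. Define $\rho_1(z)=\int_{|z|}^\infty s\rho(s)\,ds$. Then $D\rho_1=-z\rho$ and $0\leq\rho_1\leq\rho/2$. For smooth $u$, integration by parts in $z$ gives
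\begin{align}
\cD U&=r^2\int\Delta u(x+rz)\,\rho_1\,dz,\label{DU}\\
\cD^2U&=r^2\int\Delta u(x+rz)\,\big(|z|^2\rho-(N-2)\rho_1\big)\,dz .\label{DDU}
\end{align}
By approximation, these formulas hold for every solution, with $\Delta u$ read as a measure. Consequently
\begin{equation}\label{mass}
0\leq\cD U(x,r)\leq Cr^{2-N}\mu(B_r(x)),\qquad h(x,r)=\int_0^r\cD U(x,s)\frac{ds}{s}\geq0 .
\end{equation}
Moreover, as $r\to0$,
\begin{equation}\label{limit}
r^{-2}h(\cdot,r)\to\Big(\frac12\int\rho_1\Big)\Delta u\quad\textrm{in the sense of distributions}.
\end{equation}

\section{H\"older estimate for the second derivatives and proof of Theorem \ref{main}.}\label{sec main}

In this section we assume Propositions \ref{eps regularity} and \ref{thin}.

\begin{proof}[Proof of Theorem \ref{Laplacian} and \ref{main}]

Step 1: The Laplacian bound. Apply Proposition \ref{thin} with $\varepsilon=\varepsilon_0$. This fixes $\varepsilon_*$. The hypothesis of Proposition \ref{eps regularity} then holds with $r_0=(CT)^{-k}$, where $C$ is so large that $r_0\leq r_1$. Hence $h\leq CT^2r^2$ on $B_{1/2}\times(0,r_0]$. By (\ref{limit}),
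\[
0\leq\Delta u\leq CT^2\quad\textrm{in}\ B_{1/2}.
\]

Step 2: The $C^{2,\alpha}$ bound. This step is standard, and we follow Yu Wang \cite{YW}. Constants in this step may also depend on $T$ and $\|u\|_{L^\infty(B_{1/2})}$.

By Step 1, $u\in W^{2,q}_{loc}(B_{1/2})$ for all $q<\infty$. So $u$ is twice differentiable almost everywhere, and at such points $D^2u\in\Gamma$ and $S(D^2u)=f$. Since $k\geq2$, we have $|B|\leq\sigma_1(B)$ on $\Gamma_k$. Therefore $\widehat{D^2u}$ takes its values in the compact subset
\[
\mathcal K=\{B\in\Gamma_k:\ \sigma_k(B)\geq\Lambda^{-1},\ \sigma_1(B)\leq CT^2\}
\]
of $\Gamma_k$. Write $G=\sigma_k^{1/k}$, and define
\[
\widetilde G(A)=\min_{B\in\mathcal K}\,DG(B)[\widehat A].
\]
This operator is concave and uniformly elliptic on all symmetric $N\times N$ matrices. By concavity and homogeneity, $\widetilde G(A)=G(\widehat A)$ when $\widehat A\in\mathcal K$. Thus $u$ is a $W^{2,q}$ solution of $\widetilde G(D^2u)=f^{1/k}$. By Bony's maximum principle it is also a viscosity solution. The Evans-Krylov theorem and Caffarelli's Schauder theorem \cite[Theorems 6.6 and 8.1]{CC} give interior $C^{2,\alpha'}$ estimates for some $\alpha'\in(0,\alpha]$.

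To raise the exponent, fix $x_0$ and let $L$ be the linearization of $S$ at $D^2u(x_0)$. It is uniformly elliptic with constant coefficients, and
\[
|Lu(x)-Lu(x_0)|\leq|f(x)-f(x_0)|+C|D^2u(x)-D^2u(x_0)|^2\leq C|x-x_0|^{\min\{\alpha,2\alpha'\}}.
\]
The pointwise Schauder estimate for $L$ replaces $\alpha'$ by $\min\{\alpha,2\alpha'\}$ on a smaller ball. Finitely many repetitions give the bound in $C^{2,\alpha}(B_{1/4})$. Theorem \ref{Laplacian} is proved.

Step 3: Proof of Theorem \ref{main}. Given $B_{3R}(x_0)\Subset\Omega$, the function $R^{-2}u(x_0+Rx)$ satisfies (\ref{standing}) for some $\Lambda$. Call it $u$ again. For $p\geq p_k$ and $t\geq T$,
\begin{equation}\label{Chebyshev}
t^{p_k-1}\int_{B_3}(\Delta u-t)_+\leq\int_{B_3\cap\{\Delta u>T\}}(\Delta u)^{p_k}\leq T^{p_k-p}\int_{B_3}(\Delta u)^p .
\end{equation}
If $\Delta u\in L^{p_k}(B_3)$, the middle term tends to $0$ as $T\to\infty$, so (\ref{tail}) holds for some $T$. If $p>p_k$, the last term shows that $T$ can be chosen in terms of $\|\Delta u\|_{L^p(B_3)}$. Theorem \ref{Laplacian} and a covering of $\Omega'$ complete the proof.
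\end{proof}

\section{A rigidity lemma.}\label{sec rigidity}

When $f$ is constant, equality in Lemma \ref{mollification} forces $\Delta u$ to be constant on the ball. In that case $h$ is a multiple of $r^2$, and $\cD^2U=2\cD U$. We need a quantitative form of this rigidity.

\begin{lem}\label{rigidity}
Suppose (\ref{standing}) holds and $\overline B_r(x)\subset B_3$. Suppose that for some $\theta\in[0,1]$,
\begin{equation}\label{defect}
\cD^2U\leq(2-\theta)\,\cD U\qquad\textrm{at}\ (x,r).
\end{equation}
Then at $(x,r)$ we have
\begin{equation}\label{gain}
r^2\Delta U\leq C\,\cD U,\qquad S(D^2U)\geq f(x)+c_0\theta^2-\Lambda r^\alpha ,
\end{equation}
where $c_0>0$ depends only on $n,k,\Lambda$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{rigidity}]
We have $|z|^2\rho+\rho_1\geq c\rho$. Indeed, the first term suffices for $|z|\geq\frac12$, and the second for $|z|\leq\frac12$. By (\ref{DU}), (\ref{DDU}) and (\ref{defect}),
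\[
c\,r^2\Delta U\leq\cD^2U+(N-1)\cD U\leq(N+1)\cD U .
\]
This is the first inequality in (\ref{gain}). The second comes from the following claim, which does not use (\ref{defect}).

\begin{clm}\label{claim Jensen}
Let $b=\min_{\overline B_r(x)}f$ and $E=2\cD U-\cD^2U$. Then
\[
S(D^2U)\geq b\Big(1+c\Big(\frac{E}{r^2\Delta U}\Big)^2\Big).
\]
\end{clm}

First suppose that $u$ is smooth, with $D^2u\in\Gamma$ and $S(D^2u)\geq b$ on $\overline B_r(x)$. Put
\[
a(z)=\frac{\Delta u(x+rz)}{\Delta U(x,r)}>0,\qquad q=\frac1{k-1}\leq1,
\]
so that $\int a\rho=1$. Jensen's inequality for the second function in (\ref{concave}) gives
\[
\Big(\frac{S(D^2U)}{b}\Big)^q\geq\int a^{-q}\rho .
\]
For $a>0$ we have $a^{-q}\geq1-q(a-1)+\frac q2(1-a)_+^2$. Also $\int(1-a)_+\rho=\frac12\int|a-1|\rho$. Therefore
\begin{equation}\label{variance}
\frac{S(D^2U)}{b}\geq1+\frac q8\Big(\int|a-1|\rho\Big)^2 .
\end{equation}
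On the other hand, let $\chi=N\rho_1-|z|^2\rho=\mathrm{div}(z\rho_1)$. Then $\int\chi=0$ and $|\chi|\leq C\rho$. By (\ref{DU}) and (\ref{DDU}),
\[
\frac{|E|}{r^2\Delta U}=\Big|\int(a-1)\chi\Big|\leq C\int|a-1|\rho .
\]
Together with (\ref{variance}), this proves the claim in the smooth case.

In general, apply the smooth case to $U(\cdot,\delta)$. By Lemma \ref{mollification}, this function satisfies the assumptions with $b$ replaced by $\min_{\overline B_{r+\delta}(x)}f$. Every term converges as $\delta\to0$, and $\Delta U>0$. So Claim \ref{claim Jensen} holds.

Finally, (\ref{defect}) and the first inequality in (\ref{gain}) give $E\geq\theta\,\cD U\geq c\,\theta r^2\Delta U$. Since $b\geq\Lambda^{-1}$ and $b\geq f(x)-\Lambda r^\alpha$, the second inequality in (\ref{gain}) follows.
\end{proof}

\section{Maximum principle over points and scales.}\label{sec eps}

\begin{proof}[Proof of Proposition \ref{eps regularity}]
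Fix $x_0\in B_{1/2}$, and let $a=\alpha/2$. Set
\[
\tau=\frac r{r_0},\qquad P_1=r^\gamma|x-x_0|^2,\qquad P_2=r_0^{\gamma-2}r^2,
\]
and consider the barrier
\[
\Phi(x,r)=\varepsilon_0\big(P_1+(2-\tau^a)P_2\big)\qquad\textrm{on}\ \overline B_1(x_0)\times[0,r_0].
\]
It suffices to show that $h\leq\Phi$, since $\Phi(x_0,r)\leq2\varepsilon_0r_0^{-2/k}r^2$.

By hypothesis, $h\leq\Phi$ when $|x-x_0|=1$ or $r=r_0$. Both functions vanish at $r=0$. If $h>\Phi$ somewhere, then $h-\Phi$ has an interior maximum point $(x,r)$. We compute at this point, with constants independent of $\varepsilon_0$ and $r_0$.

In the variable $r$ we have $\cD U=\cD\Phi$ and $\cD^2U\leq\cD^2\Phi$. Hence
\begin{align*}
\cD U&=\varepsilon_0\big(\gamma P_1+(4-(2+a)\tau^a)P_2\big)\leq4\varepsilon_0(P_1+P_2),\\
2\cD U-\cD^2U&\geq\varepsilon_0\big(\gamma(2-\gamma)P_1+a(2+a)\tau^aP_2\big).
\end{align*}
So (\ref{defect}) holds with
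\[
\theta=c_1\,\frac{P_1+\tau^aP_2}{P_1+P_2},\qquad c_1=\frac14\min\{\gamma(2-\gamma),2a\}.
\]
Note that $\theta\geq c_1\tau^a$ always, and that $\theta\geq c_1/2$ if $P_1\geq P_2$. In particular $r^\alpha=r_0^\alpha\tau^{2a}\leq Cr_0^\alpha\theta^2$. Lemma \ref{rigidity} gives
\begin{equation}\label{eps gain}
\Delta U\leq C\varepsilon_0\,\frac{P_1+P_2}{r^2},\qquad S(D^2U)\geq f(x)+(c_0-Cr_0^\alpha)\theta^2 .
\end{equation}

Next we estimate the effect of $D^2\Phi=2\varepsilon_0r^\gamma I$. We claim that
\begin{equation}\label{eps loss}
\varepsilon_0r^\gamma(\Delta U)^{k-1}\leq C\varepsilon_0^k\theta^2 .
\end{equation}

Case 1: $P_1\geq P_2$. Then $\Delta U\leq C\varepsilon_0r^{\gamma-2}$. By (\ref{exponents}), the left side of (\ref{eps loss}) is at most $C\varepsilon_0^k$, while $\theta\geq c_1/2$.

Case 2: $P_1<P_2$. Then $\Delta U\leq C\varepsilon_0r_0^{\gamma-2}$. By (\ref{exponents}), the left side of (\ref{eps loss}) is at most $C\varepsilon_0^k\tau^\gamma$. Since $\gamma\geq1>2a$, we have $\tau^\gamma\leq\tau^{2a}\leq C\theta^2$.

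Now choose $\varepsilon_0$ and $r_1$ small. By (\ref{eps gain}), (\ref{eps loss}) and item 1 of Lemma \ref{algebra}, the matrix $D^2U-D^2\Phi$ lies in $\Gamma$, and
\[
S(D^2U-D^2\Phi)\geq f(x)+(c_0-Cr_1^\alpha-C\varepsilon_0^k)\theta^2>f(x).
\]
But up to an additive constant, $U(\cdot,r)-\Phi(\cdot,r)$ touches $u$ from below at $x$. This contradicts Definition \ref{def solution}.
\end{proof}

\section{Thin sets and proof of Proposition \ref{thin}.}\label{sec thin}

In this section the constants may also depend on $\varepsilon$. They do not depend on $T$ or on $\varepsilon_*\leq1$. We write
\[
p=p_k,\qquad m=N-d,\qquad \beta=2N+1,\qquad \gamma'=\gamma+\frac1k=2-\frac1k,
\]
and $\eta(x)=1-|x|^2/4$. Fix $r_2\in(0,\frac12]$ with $\Lambda r_2^\alpha<c_0/k^2$, where $c_0$ is the constant in Lemma \ref{rigidity}.

\begin{proof}[Proof of Proposition \ref{thin}]
Suppose that $h(x_*,r_*)>\varepsilon r_*^\gamma$ for some $x_*\in\overline B_{3/2}$ and some $r_*$ with
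\begin{equation}\label{rstar}
r_*^{-1/k}\geq C_\varepsilon T .
\end{equation}
We derive a contradiction when $C_\varepsilon$ is large and $\varepsilon_*$ is small. We may assume $r_*\leq r_2$.

Step 1: The perturbed maximum points. On $\overline B_2\times[0,r_2]$, set
\[
F(r)=r_*^\gamma\Big(1+\Big(\frac r{r_*}\Big)^{\gamma'}\Big),\qquad W(x,r)=\frac{\eta(x)^\beta\,h(x,r)}{F(r)} .
\]
The function $W$ is continuous and nonnegative. It vanishes for $r=0$ and for $|x|=2$, and $W(x_*,r_*)\geq c$. For $y\in\R^N$ define
\[
\psi(y)=\log\max_{(x,r)}\big(W(x,r)e^{\langle x,y\rangle}\big).
\]
This is a finite convex function, being a supremum of affine functions of $y$.

Let $|y|<1$, and let $(x,r)$ be a maximizing pair. Then $W(x,r)\geq e^{-4}W(x_*,r_*)$. So $|x|<2$, $r>0$, and
\begin{equation}\label{h large}
h(x,r)\geq c\,\eta(x)^{-\beta}F(r).
\end{equation}
Maximality in $r$ gives $\cD U\geq(h/F)\cD F$, with equality if $r<r_2$. Hence
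\begin{equation}\label{DU large}
\cD U(x,r)\geq c\,\eta(x)^{-\beta}\,r_*^{-1/k}\,r^{\gamma'} .
\end{equation}
By (\ref{tail}) with $t=T$, we have $\mu(B_3)\leq CT$. So $\cD U(x,r_2)\leq CT$ by (\ref{mass}). If $C_\varepsilon$ is large, then (\ref{rstar}) and (\ref{DU large}) exclude $r=r_2$. Thus the maximum in $r$ is interior, and
\[
\cD^2U\leq\frac hF\,\cD^2F=\gamma'\,\frac hF\,\cD F=\gamma'\,\cD U .
\]
Lemma \ref{rigidity} with $\theta=1/k$ and the choice of $r_2$ now give
\begin{equation}\label{strict}
D^2U(x,r)\in\Gamma,\qquad S(D^2U(x,r))>f(x).
\end{equation}

Step 2: The maximum point moves in at least $m$ directions. By Aleksandrov's theorem \cite[Theorem 14.25]{Vi}, there is a set $Y\subset B_1$ of full measure at whose points $\psi$ has a second order expansion, and the subdifferential $\partial\psi$ has the corresponding first order expansion. For each $y\in Y$ choose a maximizing pair $(x(y),r(y))$. Since $x(y)$ is a subgradient of $\psi$ at $y$, we have $x(y)=D\psi(y)$.

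\begin{clm}\label{claim rank}
For $y\in Y$, at least $m$ eigenvalues of $D^2\psi(y)$ are greater than or equal to $c\,\eta(x(y))^2$.
\end{clm}

To prove the claim, write $(x,r)=(x(y),r(y))$. Let $\delta>0$ and $Q=D^2\psi(y)+\delta I$. For small $\xi\in\R^N$ and all $x'\in B_2$,
\[
W(x',r)\,e^{\langle x',y+\xi\rangle}\leq e^{\psi(y+\xi)}\leq\exp\Big(\psi(y)+\langle x,\xi\rangle+\frac12\langle Q\xi,\xi\rangle\Big).
\]
For $x'$ near $x$, take $\xi=Q^{-1}(x'-x)$. We obtain $h(x',r)\leq e^{g(x')}$, with equality at $x'=x$, where
\[
g(x')=\psi(y)+\log F(r)-\beta\log\eta(x')-\langle x',y\rangle-\frac12\big\langle Q^{-1}(x'-x),x'-x\big\rangle .
\]
In other words, the smooth function $\phi=U(\cdot,r)-e^g$ touches $u$ from below at $x$. At $x$ we have $Dg=-\beta D\log\eta-y$, so $|Dg|\leq C\eta^{-1}$. Also $|D^2\log\eta|\leq C\eta^{-2}$. Therefore
\begin{align*}
D^2\phi&=D^2U+h\big(Q^{-1}+\beta D^2\log\eta-Dg\otimes Dg\big)\\
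&\geq D^2U+h\big(Q^{-1}-C_1\eta^{-2}I\big),
\end{align*}
where $C_1$ depends only on $N$.

Suppose $Q$ has $d+1$ eigenvalues which are at most $\eta^2/(MC_1)$. Let $\Pi$ be the projection onto the span of $d+1$ corresponding orthonormal eigenvectors. Then
\[
Q^{-1}-C_1\eta^{-2}I\geq C_1\eta^{-2}(M\Pi-I),
\]
and the right side lies in $\Gamma$ by item 2 of Lemma \ref{algebra}. With (\ref{strict}), this gives $D^2\phi\in\Gamma$ and $S(D^2\phi)\geq S(D^2U)>f(x)$. That contradicts Definition \ref{def solution}. Hence at least $N-d=m$ eigenvalues of $Q$ exceed $\eta^2/(MC_1)$. Letting $\delta\to0$ proves Claim \ref{claim rank}.

Step 3: The Laplacian is large near each maximum point. Set
\[
\omega(s)=\max\Big\{\frac s{r_*},\frac{r_*}s\Big\}^{1/k}.
\]
We show that for each $y\in Y$ there is $s=s(y)\in(0,r_2]$ such that, with $x=x(y)$,
\begin{equation}\label{good scale}
\cD U(x,s)\geq c\,\eta(x)^{-\beta}s^\gamma\omega(s).
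\end{equation}
If $r(y)\geq r_*$, this is (\ref{DU large}) with $s=r(y)$. Suppose $r(y)<r_*$. Since $\gamma-\frac1k\geq\frac12$, we have
\[
\int_0^{r(y)}s^\gamma\omega(s)\frac{ds}s\leq2r_*^\gamma .
\]
On the other hand, (\ref{mass}) and (\ref{h large}) give
\[
\int_0^{r(y)}\cD U(x,s)\frac{ds}s=h(x,r(y))\geq c\,\eta(x)^{-\beta}r_*^\gamma .
\]
So (\ref{good scale}) holds for some $s\leq r(y)$. By (\ref{mass}) again, it implies
\begin{equation}\label{ball mass}
\mu(B_s(x))\geq c\,\eta(x)^{-\beta}\,\omega(s)\,s^{-2/k}\,|B_s| .
\end{equation}

Step 4: Counting. For $i\in\mathbb Z$ and $j\geq0$, put $s_i=2^{-i}r_*$ and
\[
Y_{ij}=\big\{y\in Y:\ s_i/2<s(y)\leq s_i,\quad 2^{-j-1}<\eta(x(y))\leq2^{-j}\big\}.
\]
These sets cover $Y$. Fix $(i,j)$ with $Y_{ij}\neq\emptyset$, so that $s_i\leq1$. Choose a maximal family of points $x_l=x(y_l)$, $y_l\in Y_{ij}$, $1\leq l\leq\mathcal N$, whose mutual distances are at least $2s_i$.

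We first bound $\mathcal N$. The balls $B^l=B_{s(y_l)}(x_l)$ are disjoint and lie in $B_3$. By (\ref{ball mass}),
\[
\mu(B^l)\geq2t\,|B^l|,\qquad\textrm{where}\quad t=c\,2^{j\beta}\,2^{|i|/k}\,s_i^{-2/k}.
\]
Since $2^{|i|}\geq s_i/r_*$ and $s_i\leq1$, we have $t\geq c\,r_*^{-1/k}$. By (\ref{rstar}), $t\geq T$ if $C_\varepsilon$ is large. We now fix $C_\varepsilon$. Condition (\ref{tail}) gives
\[
c\,\mathcal N\,t\,s_i^N\leq\sum_l\int_{B^l}(\Delta u-t)_+\leq\varepsilon_*t^{1-p}.
\]
Because $2p/k=d$, it follows that
\begin{equation}\label{count}
\mathcal N\,s_i^m\leq C\varepsilon_*\,t^{-p}s_i^{-d}=C\varepsilon_*\,2^{-j\beta p}\,2^{-|i|p/k}.
\end{equation}

Next we bound the outer measure of $Y_{ij}$. The subdifferential of the uniformly convex function $\psi(y)+s_i|y|^2/2$ has a Lipschitz inverse $\Psi:\R^N\to\R^N$. For $y\in Y_{ij}$, let $z=x(y)+s_iy$. Then $\Psi(z)=y$, and $\Psi$ is differentiable at $z$ with
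\[
D\Psi(z)=\big(D^2\psi(y)+s_iI\big)^{-1}.
\]
By Claim \ref{claim rank},
\begin{equation}\label{Jacobian}
|\det D\Psi(z)|\leq C\,4^{jm}s_i^{-d}.
\end{equation}
By the maximality of the family, $z\in\bigcup_lB_{3s_i}(x_l)$. Let $Z$ be the measurable set of all points of this union at which $\Psi$ is differentiable and (\ref{Jacobian}) holds. Then $Y_{ij}\subset\Psi(Z)$. The area formula and (\ref{count}) give
\[
|Y_{ij}|\leq C\,4^{jm}s_i^{-d}\,\mathcal N s_i^N\leq C\varepsilon_*\,2^{j(2m-\beta p)}\,2^{-|i|p/k}.
\]

Finally, $\beta p\geq2N+1>2m$. Summing over $i$ and $j$, we obtain
\[
|B_1|=|Y|\leq C\varepsilon_* .
\]
This is impossible when $\varepsilon_*$ is small, and the proposition follows.
\end{proof}

\section{Proof of Theorem \ref{Liouville}.}\label{sec Liouville}

Let $u_R(x)=R^{-2}u(Rx)$, which solves the same equation. By hypothesis, $\|\Delta u_R\|_{L^p(B_3)}$ is bounded along a sequence $R\to\infty$. By (\ref{Chebyshev}), these functions satisfy (\ref{tail}) with one value of $T$. Theorem \ref{Laplacian}, with $\alpha=\frac12$, shows that $\Delta u$ is bounded on the whole space and that $u\in C^{2,\alpha}_{loc}$. By Schauder theory $u$ is smooth. Since $k\geq2$, the matrix $\widehat{D^2u}$ is also bounded on the whole space.

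Hence we can subtract from $u_R$ an affine function in the real case, or a pluriharmonic function in the complex case, so that the difference $v_R$ is bounded on $B_{1/2}$ independently of $R$. In the real case this is Taylor's formula. In the complex case it is the $\partial\bar\partial$-lemma with a sup norm estimate: a smooth closed real $(1,1)$-form $\Theta$ on $B_3$ has a potential on $B_1$ which is bounded by $C\sup|\Theta|$ (see \cite[Section 2]{CW2}).

The subtraction does not change $\widehat{D^2u_R}$ or $\Delta u_R$. So the proof of Theorem \ref{Laplacian} (Step 2 in Section \ref{sec main}) bounds $v_R$ in $C^{2,\alpha}(B_{1/4})$, independently of $R$. Scaling back, we obtain
\[
[\widehat{D^2u}]_{C^\alpha(B_{R/4})}\leq CR^{-\alpha},
\]
with $C$ independent of $R$. Letting $R\to\infty$ shows that $\widehat{D^2u}$ is constant. \qed

\section{Appendix A: Sharpness of the exponent.}

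For completeness we verify the examples from \cite{Po,U90,Bl}. They depend only on the first $k$ coordinates.

Case 1: The real equation with $k\geq3$. Let $x'=(x_1,\dots,x_{k-1})$ and
\[
u=(1+x_k^2)\,|x'|^\gamma .
\]
Where $x'\neq0$, a direct computation gives
\[
\sigma_k(D^2u)=\gamma^{k-1}(1+x_k^2)^{k-2}\big(2(\gamma-1)(1+x_k^2)-4\gamma x_k^2\big).
\]
Since $\gamma>1$, the right side is a smooth positive function $f$ near the origin.

Case 2: The complex equation with $k\geq2$. Let $x'=(z_1,\dots,z_{k-1})$ and
\[
u=(1+|z_k|^2)\,|x'|^\gamma .
\]
Where $x'\neq0$, we have $\sigma_k(u_{i\bar j})=(1-\frac1k)^k(1+|z_k|^2)^{k-2}$, which is again a smooth positive function $f$.

In both cases, near the origin and away from the subspace $V=\{x'=0\}$, the matrix $\widehat{D^2u}$ is nonnegative of rank $k$. So $u$ is a classical admissible solution there. At a point of $V$, no $C^2$ function touches $u$ from above, because $\gamma<2$. If $\phi$ touches $u$ from below at such a point, then $D^2\phi\leq0$ on $V$. Restricting a matrix in $\Gamma_j$ to a hyperplane gives a matrix in $\Gamma_{j-1}$. So the restriction to $V$ of a matrix in $\Gamma$ has positive trace, and thus $D^2\phi\notin\Gamma$. Therefore $u$ is a solution in the sense of Definition \ref{def solution}, and it is not $C^2$.

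The subspace $V$ has real codimension $d\geq2$. Near $V$, both $\Delta u$ and $|D^2u|$ are comparable to $|x'|^{-2/k}$, and $u\in W^{2,1}_{loc}$. Hence, in a small ball about the origin, $|\{\Delta u>t\}|$ is comparable to $t^{-dk/2}=t^{-p_k}$ for large $t$. In particular $u\in W^{2,p}$ for all $p<p_k$. So the exponent in Theorem \ref{main} cannot be lowered.

\end{document}
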